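# Rotational invariance of the near-critical planar random-cluster model, and the round Wulff crystal

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1\le q\le4$ we prove that the near-critical random-cluster model on $\mathbb Z^2$ is asymptotically rotationally invariant, and that its Wulff crystal tends to a disk as $p\to p_c$. We show that the near-critical scaling limit exists as soon as the critical one does. For the Ising model and the three- and four-state Potts models, we prove the surface-order large deviation principle in every box much larger than the correlation length. This establishes the conjecture $\nu_{\mathcal W}=1$ of Cerf and Messikh.

## 1. Results

Fix $1\le q\le4$ and let $\phi_p$ be the random-cluster (FK) measure on $\mathbb Z^2$. For $p<p_c$ put
$$\tau_p(x)=-\lim_{n\to\infty}\tfrac1n\log\phi_p(0\leftrightarrow\lfloor nx\rfloor),\qquad \xi(p)=1/\tau_p(1,0).$$
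The norm $\tau_p$ is the inverse correlation length at $p$ and the surface tension at the dual parameter $p^*$. The Wulff crystal is $W_p=\{y:y\cdot x\le\tau_p(x)\ \forall x\}$. For $p>p_c$ put $\xi(p)=\xi(p^*)$. Scaling limits are taken in the compact quad-crossing space $\mathcal H$ of Schramm and Smirnov [SS].

**Previous work.**

- Cerf and Messikh [CM] obtained a round Ising droplet in boxes of side $n$ with $n(T_c-T)^{20}\to\infty$. They conjectured that the optimal exponent $\nu_{\mathcal W}$ is $1$.
- The limiting Wulff crystal was known to be round for $q=2$, by exact computation, and for site percolation on the triangular lattice [D].
- Manolescu and Mohanarangan [MM] proved roundness for $p=p_c(q)$ as $q\downarrow4$. They state the case $1\le q\le4$, $p\uparrow p_c$, as open, and explain that the star–triangle method is unavailable when $p\ne p_c$.
- Near-critical scaling limits were known for triangular site percolation [GPS2, Y] and for the FK-Ising interface [O2]. The percolation method, which switches pivotal sites independently, does not extend to $q>1$; see [DGP].

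**Theorem 1.** Let $1\le q\le4$.

(a) Every subsequential limit, as $p\to p_c$, of $\phi_p$ on $\xi(p)^{-1}\mathbb Z^2$ is invariant under all rotations.

(b) As $p\uparrow p_c$, $\xi(p)\tau_p(u)\to1$ uniformly over unit vectors $u$. Hence $\xi(p)W_p$ converges to the unit disk.

**Theorem 2.** Let $1\le q\le4$, and assume that $\phi_{p_c}$ on $N^{-1}\mathbb Z^2$ converges in $\mathcal H$ as $N\to\infty$. Then $\phi_p$ on $\xi(p)^{-1}\mathbb Z^2$ converges in $\mathcal H$ as $p\uparrow p_c$, and also as $p\downarrow p_c$.

The hypothesis follows from convergence of the critical loops to CLE, since loops determine crossings (see [GPS1, §2.3]). That convergence is proved in [KS] for $q=2$, and in the recent preprints [ADHLM] for $q=4$ and [O1] for all $q\in[1,4]$. Theorems 1 and 3 do not use it.

Now let $q\in\{2,3,4\}$, and represent the Potts colours by unit vectors $v_1,\dots,v_q$ forming a regular simplex. Consider the Potts model on $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$ with boundary colour $v_1$, at the temperature corresponding to $p>p_c$. With $\theta=\phi_p(0\leftrightarrow\infty)$, set
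$$X_n=\frac1{\theta n^2}\sum_{x\in\Lambda_n}\sigma_x\delta_{x/n}.$$
This is a vector measure on $D=[-1,1]^2$. Fix any dense sequence $(g_j)$ in $C(D)$ with $g_1=1$, and use the distance $\sum_j2^{-j}(1\wedge|X(g_j)-Y(g_j)|)$. For $u:D\to\{v_1,\dots,v_q\}$, extended by $v_1$ outside $D$ and identified with $u\,dx$, let
$$\mathcal J(u)=\tfrac12\sum_i\operatorname{Per}\{u=v_i\}$$
be the Euclidean length of its interfaces. Put $\mathcal J=\infty$ on all other measures.

**Theorem 3.** If $p\downarrow p_c$ and $t=n/\xi(p)\to\infty$, however slowly, then $X_n$ satisfies a large deviation principle with speed $t$ and good rate function $\mathcal J$.

For $q=2$ and $0<a<\pi$, conditionally on $X_n(D)\le4-2a$, the measure $X_n$ concentrates on the profiles whose minus phase is a disk of area $a$. This fails when $t$ is held at a large constant. In particular, $\nu_{\mathcal W}=1$.

**Method.** Section 3 shows that all monotone local perturbations have the same long-range effect, up to a scalar. Section 4 uses this to trade a change of $p$ for a Poisson process of small round holes in the *critical* model. The comparison of derivatives there is in the spirit of [AG]. Section 5 shows that the model with holes is determined by the critical scaling limit, and so inherits its symmetries.

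## 2. Tools

Write $\phi_n^\zeta$ for the FK measure on $\Lambda_n$ with boundary condition $\zeta$, where $0$ is free and $1$ is wired. Constants $c,C$ depend only on $q$ unless indicated. The parameter $p$ is near $p_c$, and integer parts are omitted. We freely use the FKG inequality, monotonicity in boundary conditions and the Markov property.

### Quoted results

Let $L=L(p)$ be the characteristic length, the first scale at which square-crossing probabilities leave a fixed interval around $1/2$.

**RSW** [DM, Thm 2.1]. At scales $O(L)$, a rectangle of bounded aspect ratio has an open crossing with probability at least $c$, whatever the configuration at a proportional distance from it. The same holds for dual crossings. By FKG, it also holds for paths and circuits in corridors made of boundedly many such rectangles.

**Decay** [DM, Thm 1.3, Prop. 2.13]. We have $L\asymp\xi$. For $p<p_c$, $\phi^1_{3n}(\Lambda_n\leftrightarrow\partial\Lambda_{2n})\le Ce^{-cn/\xi}$.

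**The function $\Delta$.** Let $e$ be an edge at the origin. For $q>1$, let $\Delta(n)=\phi_n^1(\omega_e)-\phi_n^0(\omega_e)$ at $p_c$. For $q=1$, let $\Delta(n)$ be the critical four-arm probability. For $n\le m$,
$$c(n/m)^{2-c}\le\frac{\Delta(m)}{\Delta(n)}\le C(n/m)^c,\qquad |p-p_c|L^2\Delta(L)\le C.\tag{1}$$
At parameter $p$, for $2n\le m\le L$, any event $A$ on $\Lambda_n$ and any $\zeta,\zeta'$,
$$\phi_m^\zeta(A)\le\big(1+C\Delta(m)/\Delta(n)\big)\phi_m^{\zeta'}(A).\tag{2}$$
For $q>1$ we also have $\phi_m^1(\omega_e)-\phi_m^0(\omega_e)\asymp\Delta(m)$ at parameter $p$. These facts are from [DM, Thm 1.6, Cor. 1.7, Prop. 1.8, §2].

For $q=1$, (2) is trivial and (1) is in [Ke, N]. Those papers also show, for $n\le m\le L$, that four alternating arms cross $\Lambda_m\setminus\Lambda_n$ with probability $\asymp\Delta(m)/\Delta(n)$, and that $e$ is pivotal for crossing $\Lambda_m$ with probability $\asymp\Delta(m)$.

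**Critical rotational invariance** [DKKMO]. Every subsequential scaling limit of $\phi_{p_c}$ in $\mathcal H$ is rotationally invariant.

### Mixing above $\xi$

Let $U$ be an edge set of diameter at most $d'$, and let $d'\ge d\ge\xi$. Conditioning on the edges at distance at least $d$ from $U$ multiplies the probability of any event on $U$ by
$$1+O\big((d'/\xi)^2e^{-cd/\xi}\big),\tag{3}$$
provided this error is small.

To see this, assume $p<p_c$ by duality, and let $V$ be the $d$-neighbourhood of $U$. The density of $\phi_V^\zeta$ with respect to $\phi_V^0$ on $U$ is increasing, so it is extremal at the two constant configurations. Exploring the cluster of $\partial V$ shows that these values lie in $[s,1/s]$, where $s=\phi^1_V(U\nleftrightarrow\partial V\mid U\text{ open})$. Now apply Decay to boxes halfway between $U$ and $\partial V$.

### Test functions

Let $Q$ be a bi-Lipschitz embedding of $[-2,2]^2$ in the plane. For $|s|\le1/2$, let $Q_s$ be its restriction to $[-1-s,1+s]\times[-1+s,1-s]$. Let $A_s$ be the event that $Q_s$ is crossed from left to right. A *test function* is a finite product of functions
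$$\frac1w\int_{-w}^0 1_{A_s}\,ds,\qquad 0<w\le1/4 .$$

Test functions are increasing. They are continuous on $\mathcal H$, because $A_{s'}$ is closed and lies in the interior of $A_s$ when $s<s'$. Letting $w\downarrow0$ shows that they determine laws on $\mathcal H$, since crossings of a dense family of quads generate its Borel sets [SS].

Changing the configuration inside a sufficiently small open or dual circuit does not affect $A_s$. Indeed, a crossing cannot enter a small dual circuit, and a blocking path cannot enter a small open one.

### Circuits

An *FK measure* will mean one on a finite graph, with boundary conditions realised by identifying vertices. It is *regular in $\Lambda_n$* if the graph contains $\Lambda_n$, with attachments and identifications only along $\partial\Lambda_n$.

**Lemma 4.** Let $\mu$ be an FK measure and $F$ an increasing function.

(a) Let $U$ be a vertex set and $G\ge0$ a decreasing function. Suppose that on $\{G>0\}$, closing the clusters that meet $U$ does not change $F$. Then
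$$\mu(FG)\le\mu(G)\,\mu(F\mid\text{all edges touching $U$ are closed}).$$

(b) Let $\mu$ be regular in $\Lambda_{4m}$, with $4m\le L$. Suppose that $F$ is unaffected by changes inside open circuits in $\Lambda_{3m}$. Let $F_m^+$ and $F_m^-$ be its means given that $\Lambda_m$ is all open or all closed. Then
$$F_m^--F_{4m}^-\ge c\,(F_m^+-F_m^-).$$

*Proof.* (a) Condition on all edges touching the clusters of $U$. The other edges form an FK measure on the graph with the revealed edges deleted. Apply FKG there, and then monotonicity in the deleted set.

(b) Condition $\Lambda_m$ to be closed. With probability at least $c$, there is an open circuit around $\Lambda_{2m}$ in $\Lambda_{3m}$. Given the innermost one and its interior, the mean of $F$ is at least $F_m^+$. Given that there is none, it is at least $F_{4m}^-$. ∎

## 3. A ratio limit theorem

In this section $\mu$ is regular in $\Lambda_{2R}$, where $2R\le L$, and all scales are at most $R$.

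Let $\pi_n$ be the partition of $\partial\Lambda_n$ induced by open paths in $\Lambda_n$. Let $\Pi_n$ be its set of possible values, with coarser partitions regarded as larger, and with extremes $\mathbf0,\mathbf1$. Given the configuration in $\Lambda_n$, the rest has law $\mu^{\pi_n}$, the FK measure with $\Lambda_n$ replaced by the identifications $\pi_n$. So $(\pi_n)$ is a monotone Markov chain.

A *charge* is a signed measure of total mass zero on some $\Pi_n$. We transport it by the chain to $\Pi_m$ for $m\ge n$, and put
$$\|\nu\|_m=\sup_{F:\Pi_m\to[0,1]}\nu(F),\qquad[\nu]_m=\|\nu\|_m/\Delta(m).$$
Write $\nu\succeq0$ if $\nu(F)\ge0$ for all increasing $F$. Transport preserves this property.

Two charges are special.

- The charge $\chi_m=\delta_{\mathbf1}-\delta_{\mathbf0}$ on $\Pi_m$. Every charge on $\Pi_m$ satisfies $\nu\preceq\|\nu\|_m\chi_m$.
- The edge charge $\gamma(F)=\operatorname{Cov}_\mu(F,f)$, where $f$ counts the open edges among those from $0$ to $(1,0)$ and $(0,1)$. By FKG, $\gamma\succeq0$.

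**Theorem 5.** For every $\varepsilon>0$ there are $A$ and $r_0$ such that the following holds for $r\ge r_0$ and $R\ge Ar$. If $\nu\succeq0$ on $\Pi_r$ and $[\nu]_r\le1$, then $[\nu-\alpha\gamma]_R\le\varepsilon$ for some $\alpha\in[0,C]$.

This plays the role of the four-arm ratio limit theorem of [GPS1]. The estimates of [DM] compare such effects only up to constants.

### 3.1 Bounds up to constants

Let $D_k$ be the event that all edges outside $\Lambda_k$ are closed.

**Lemma 6.** Let $q>1$, $n\le k$, and $\pi\le\pi'$ in $\Pi_n$. Then
$$\|\delta_{\pi'}-\delta_\pi\|_{4k}\le C\big(1-\mu^{\pi'}(D_k)/\mu^\pi(D_k)\big).$$

*Proof.* Let $F:\Pi_{4k}\to[0,1]$. For $\zeta\in\Pi_k$ put $\bar F(\zeta)=\mu^\zeta(F)$ and $w(\zeta)=1/\mu^\zeta(D_k)$. Suppose that $\zeta'$ arises from $\zeta$ by merging two blocks $a,b$, and let $s=\mu^\zeta(a\leftrightarrow b)$. Then
$$\frac{d\mu^{\zeta'}}{d\mu^\zeta}=\frac{1+(q-1)1_{a\leftrightarrow b}}{1+(q-1)s}.\tag{4}$$
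Hence $w(\zeta')=(1+(q-1)s)\,w(\zeta)$.

The merger alters $\pi_{4k}$ only if both $a$ and $b$ are connected to $\partial\Lambda_{4k}$. By FKG with an open circuit, this has $\mu^\zeta$-probability at most $Cs$. With (4), we get $|\bar F(\zeta')-\bar F(\zeta)|\le Cs$.

Therefore, for a large constant $C'$, the function $w\,(C'-\bar F)$ increases when an edge of $\Lambda_k$ is opened. Its mean under $\mu^\pi(\cdot\mid D_k)$ is $(C'-\mu^\pi F)/\mu^\pi(D_k)$, and this is thus increasing in $\pi$. Rearranging proves the lemma. ∎

**Lemma 7.** Every charge on $\Pi_n$ satisfies $[\nu]_m\le C_1[\nu]_n$ for $m\ge n$. Moreover $[\gamma]_m\le C_1$, and some increasing $T_m:\Pi_m\to[0,1]$ has $\gamma(T_m)\ge c_1\Delta(m)$.

*Proof.* For the upper bounds, it suffices to show that $\|\delta_\pi-\delta_{\mathbf0}\|_m\le C\Delta(m)/\Delta(n)$ for $m\ge8n$. If $q=1$, this holds because $\pi$ affects $\pi_m$ only on the four-arm event. If $q>1$, apply Lemma 6 with $k=m/4$. We have $\mu^\pi(D_k)\ge\mu^{\mathbf1}(D_k)$, and Bayes' formula with (2) gives $\mu^{\mathbf1}(D_k)/\mu^{\mathbf0}(D_k)\ge1-C\Delta(m)/\Delta(n)$.

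For $q=1$, let $T_m$ indicate a left–right crossing of $\Lambda_m$. For $q>1$, consider the density of $\phi^1_{2m}-\phi^0_{2m}$ with respect to $\mu$ on $\Lambda_m$. It is an increasing function of $\pi_m$, and it is bounded by (2). Its covariance with $f$ is $\phi^1_{2m}(f)-\phi^0_{2m}(f)\asymp\Delta(m)$. Rescale it to take values in $[0,1]$. ∎

### 3.2 Transporting a disagreement

For $0\le j\le n$ let
$$S_j=[-10n+j,\,10n-j]\times[4n-j,\,7n+j].$$
Let $E_j^n$ be the event that $S_j$ and its three rotations by right angles all have lengthwise dual crossings. This event is decreasing and has probability at least $c$. It produces a dual circuit around $\Lambda_{2n}$ in $\Lambda_{11n}$.

**Lemma 8.** Let $\mathsf P$ be an FK measure, and let $\mathsf P'=h\mathsf P$ be a probability measure with $h$ increasing. Assume that $\mathsf P'$ is an FK measure or that $\frac12\le h\le\frac32$. Suppose that $n$ is large in terms of $\varepsilon$, and that $\mathsf P(E_j^n)-\mathsf P'(E_j^n)\ge\varepsilon$ for all $j$.

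Then, after a rotation by a multiple of a right angle, there are $j$ and $w\ge c\varepsilon n$ with the following property. Let $H$ be the event that $S_{j+w}$ has a vertical open crossing, and $H^*$ the event that $S_j$ has a horizontal dual crossing. Suppose that:

- $W$ and $W^*$ are disjoint edge sets, with $W$ avoiding $S_j$ and $W^*$ avoiding $S_{j+w}$;
- $G$ is an increasing event on $W$, and $G^*$ is a decreasing event on $W^*$;
- each of these events has $\mathsf P$-probability at least $\kappa$, given all edges outside its set.

Then some coupling $\omega\le\omega'$ of $\mathsf P$ and $\mathsf P'$ has $\omega'\in H\cap G$ and $\omega\in H^*\cap G^*$ with probability at least $c(\varepsilon,\kappa)>0$.

*Proof.* Let $g(j)$ be the sum of the $\mathsf P$-probabilities of the four widthwise open crossings at index $j$. Define $g'(j)$ likewise for $\mathsf P'$. A monotone coupling shows that $g'-g\ge\varepsilon$.

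The function $g'$ decreases and lies in $[0,4]$. So with $w=\varepsilon n/20$, some $j$ has $g'(j+w)-g(j)\ge\varepsilon/2$. For one of the four rotations, any monotone coupling therefore gives the event $\{\omega'\in H,\ \omega\in H^*\}$ probability at least $s=\varepsilon/8$.

Resample both configurations on $W$, coupling their conditional laws monotonically. This gives a new monotone coupling and does not affect $H^*$. Let $Y=\mathsf P'(H\mid\omega'|_{W^c})$. The event $\{\omega'\in H,\ Y<s/2\}$ has probability at most $s/2$. So $\{\omega\in H^*,\ Y\ge s/2\}$ has probability at least $s/2$.

By FKG, applied to $\mathsf P'$ in the first case and to $\mathsf P$ in the second, $\mathsf P'(H\cap G\mid\omega'|_{W^c})\ge\kappa Y/9$. The new coupling thus gives $\{\omega'\in H\cap G,\ \omega\in H^*\}$ probability at least $\kappa s^2/36$. Now resample $W^*$, which does not affect $H\cap G$, and argue symmetrically. ∎

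The rectangles $S_j$ and $S_{j+w}$ form a cross with four protruding ends of length $w$. We always include in $G$ a transversal open crossing of each end of $S_{j+w}$, and in $G^*$ a transversal dual crossing of each end of $S_j$. These meet the crossings given by $H$ and $H^*$. By RSW, we can then prolong the open path of $\omega'$ and the dual path of $\omega$ along four disjoint corridors of width and separation $cw$.

### 3.3 A minorisation

**Proposition 9.** For every $\varepsilon\in(0,1)$ there are $c_\varepsilon>0$ and $n_\varepsilon$ with the following property. Let $n\ge n_\varepsilon$ and $m=64n$. If $\nu\succeq0$ on $\Pi_n$ and $\|\nu\|_m\ge\varepsilon\|\nu\|_n$, then on $\Pi_{64m}$
$$\nu\succeq c_\varepsilon\|\nu\|_m\,(\chi_m-\varepsilon\chi_{64m}).$$

*Proof.* Constants in this proof may depend on $\varepsilon$. It suffices to show that $\nu(F)\ge c\|\nu\|_n$ whenever $F:\Pi_{64m}\to[0,1]$ is increasing and $\chi_m(F)\ge\varepsilon$.

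By Strassen's theorem, $\nu/\|\nu\|_n$ is an average of charges $\delta_{\pi'}-\delta_\pi$ with $\pi\le\pi'$. A proportion at least $\varepsilon/2$ of them have $\|\delta_{\pi'}-\delta_\pi\|_m\ge\varepsilon/2$. Fix such a pair. We must prove that
$$\mu^{\pi'}(F)-\mu^\pi(F)\ge c.\tag{5}$$

**The case $q>1$.** Let
$$R_1=[\tfrac45m,\tfrac65m]\times[-\tfrac m{10},\tfrac m{10}],\qquad B_1=[\tfrac34m,\tfrac54m]\times[-\tfrac m4,\tfrac m4].$$
Let $R_i,B_i$, for $i=2,3,4$, be their successive rotations by right angles. Let $G_i$ be the event that $R_i$ is crossed lengthwise, by an open path for odd $i$ and by a dual path for even $i$.

Put free boundary conditions on $B_i$ for odd $i$, and wired ones for even $i$. Under these measures $G_i$ has probability at least some $c_0$. Let $\mathcal A_i$ be the event that its conditional probability, given the edges of $B_i\cap\Lambda_m$, is at least $c_0/2$. This event is increasing for odd $i$ and decreasing for even $i$. By monotonicity, under any boundary condition on $B_i$:

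- $\mathcal A_i$ has probability at least $c_0/2$;
- on $\mathcal A_i$, the conditional probability of $G_i$ is at least $c_0/2$.

*Inside $\Lambda_m$.* The density $h=d\mu^{\pi'}/d\mu^\pi$ is increasing and depends only on connections between vertices of $\partial\Lambda_n$. Lemma 6 gives $\mu^\pi(h\mid D_{16n})\le1-c$. Lemma 4(a), with $U$ the complement of $\Lambda_{16n}$, then gives $\mu^{\pi'}(E^n_j)\le(1-c)\mu^\pi(E^n_j)$ for every $j$.

Apply Lemma 8, with corridors in $\Lambda_m\setminus\Lambda_{2n}$ leading to $B_1,\dots,B_4$, and with the events $\mathcal A_i$ included in $G$ and $G^*$. Disjoint corridors exist because open and dual ends alternate at both extremities. Restrict the resulting coupling to $\Lambda_m\setminus\Lambda_n$. We obtain configurations $\eta\le\eta'$ for which, with probability at least $c$, both of the following hold:

- $\eta'\in\mathcal A_1\cap\mathcal A_3$, and $\eta'$ has mutually connected vertical open crossings $\Gamma_1,\Gamma_3$ of $R_1\cap\Lambda_m$ and $R_3\cap\Lambda_m$;
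- $\eta\in\mathcal A_2\cap\mathcal A_4$, and $\eta$ has horizontal dual crossings of $R_2\cap\Lambda_m$ and $R_4\cap\Lambda_m$, joined by a dual path avoiding $B_1\cup B_3$.

Since $\mu^{\pi'}(F\mid\eta')\ge\mu^\pi(F\mid\eta)$ always, it suffices to find a gap $c$ for such pairs.

Let $\tilde\eta$ equal $\eta'$ on $B_1\cup B_3$ and $\eta$ elsewhere. Put $\mathsf P=\mu^\pi(\cdot\mid\tilde\eta)$. Then $\mu^\pi(F\mid\eta)\le\mathsf P(F)$. Also, $\mu^{\pi'}(\cdot\mid\eta')$ dominates the measure obtained from $\mathsf P$ by identifying $\Gamma_1$ with $\Gamma_3$. By (4), the gap is at least
$$\frac{q-1}q\operatorname{Cov}_{\mathsf P}(F,1_{\Gamma_1\leftrightarrow\Gamma_3}).\tag{6}$$

*Outside $\Lambda_m$.* By both parts of Lemma 4,
$$\mathsf P(F\mid E_j^{4m})\le F^-_{4m}\le F_m^--c\le\mathsf P(F)-c.$$
So Lemma 8 applies at scale $4m$ to $\mathsf P$ and $\mathsf P'=\big(1+\frac12(F-\mathsf PF)\big)\mathsf P$.

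Take corridors outside $\Lambda_m$ ending in transversal crossings of the outer quarters of $R_1,\dots,R_4$. Include the events $G_i$ in $G$ and $G^*$, which is allowed because $\tilde\eta$ lies in every $\mathcal A_i$. With probability at least $c$, the configuration $\omega'$ then connects $\Gamma_1$ to $\Gamma_3$, while $\omega$ completes the dual path of $\tilde\eta$ to a closed dual curve.

This curve crosses the horizontal axis between $\Gamma_1$ and $\Gamma_3$ an odd number of times, so it separates them. Hence $\mathsf P'(\Gamma_1\leftrightarrow\Gamma_3)-\mathsf P(\Gamma_1\leftrightarrow\Gamma_3)\ge c$. This difference is half the covariance in (6), which proves (5).

**The case $q=1$.** Explore all interfaces from $\partial\Lambda_n$ outwards until they return or hit $\partial\Lambda_{m/2}$. Independently, explore those from $\partial\Lambda_{64m}$ inwards until they return or hit $\partial\Lambda_{2m}$. The unexplored annulus is bounded on each side by alternating open and dual arcs.

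The partitions $\pi,\pi'$ induce non-crossing partitions of the inner open arcs. These differ with probability at least $\varepsilon/2$. The function $F$ becomes an increasing function of the partition of the outer open arcs. With probability at least $\varepsilon/2$, its extreme values differ by at least $\varepsilon/2$. By separation of interfaces [Ke, N], with probability at least $c$ both events occur and all endpoints of arcs are $cm$ apart. There are then at most $C$ arcs.

Number the outer open arcs cyclically. For some $j$, adding arc $j+1$ to the block $\{1,\dots,j\}$, with all other arcs singletons, raises $F$ by at least $c$. Choose inner open arcs $a,b$ joined by $\pi'$ but not by $\pi$. As $\pi$ is non-crossing, there are two inner dual arcs that separate $a$ from $b$ and split no block of $\pi$.

By RSW, the following occur together with probability at least $c$:

- open paths join $a$ to the arcs $1,\dots,j$, and $b$ to arc $j+1$;
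- a dual path joins one of the two inner dual arcs to the outer dual arc between $j$ and $j+1$;
- dual paths join the other to all outer dual arcs met on going from $j+1$ round to $1$.

Replacing $\pi$ by $\pi'$ then raises $F$ by at least $c$, which proves (5). ∎

### 3.4 Proof of Theorem 5

Assume $\varepsilon\le c_1/(2C_1)$. Put $n_k=64^{2k}r$, and for a constant $a>0$ to be chosen, define on $\Pi_{n_k}$
$$\nu_k=\nu-ka\gamma+a\varepsilon\sum_{j=1}^k\Delta(n_j)\chi_{n_j}.$$

Suppose that $\nu_k\succeq0$. Testing against $T_{n_k}$ and using Lemma 7 gives $kac_1\le C_1+ka\varepsilon C_1$. Hence $ka\le2C_1/c_1$, and so $[\nu_k]_{n_k}\le C$, with $C$ independent of $a$ and $\varepsilon$.

Suppose also that $[\nu_k]_m>\varepsilon$, where $m=64n_k$. Then Proposition 9 applies with parameter $\varepsilon'=c\varepsilon$, for a small constant $c$. Choose $a=c_{\varepsilon'}\varepsilon/C_1$. Since $\gamma\preceq C_1\Delta(m)\chi_m$,
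$$\nu_k\succeq aC_1\Delta(m)\,(\chi_m-\varepsilon'\chi_{n_{k+1}})\succeq a\gamma-a\varepsilon\Delta(n_{k+1})\chi_{n_{k+1}}.$$
That is, $\nu_{k+1}\succeq0$.

Since $ka$ stays bounded, this induction must stop. So some $k\le C/a$ has $[\nu_k]_{64n_k}\le\varepsilon$. Lemma 7 now gives $[\nu-ka\gamma]_R\le C\varepsilon$. Renaming $\varepsilon$ finishes the proof. ∎

## 4. Trading temperature for holes

We work in lattice units, and evaluate test functions after rescaling by $1/N$. Let $r=\delta N$. *Holes* are disks whose centres form a Poisson process of intensity $\rho=\kappa/N^2$, with independent radii uniform in $[r,2r]$. Given the holes, we condition every edge with an endpoint in a hole to be closed.

Let $\Psi_N^\kappa$ be the resulting average of conditioned *critical* measures, using the holes centred within distance $MN$ of the origin.

**Theorem 10.** Fix $C_0$, $\eta>0$ and finitely many test functions. Take $M$ large enough, then $\delta$ small enough, then $N$ large enough. For every $p<p_c$ with $N\le C_0L(p)$, there is $\kappa\le C(C_0)\delta^{-2}$ such that
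$$|\phi_p(F)-\Psi_N^\kappa(F)|\le\eta$$
for all the given test functions $F$.

*Proof.* Work on the torus of side $4MN$. For any holes and any parameter at most $p_c$, RSW shows that boundary conditions on $\Lambda_{MN/2}$ change the mean of $F$ by at most $C_FM^{-c}$. So it suffices to prove the statement on the torus, with $M$ fixed.

Let $\beta_0$ and $\beta_c$ be the values of $\log\frac p{1-p}$ at $p$ and $p_c$. For $\beta\in[\beta_0,\beta_c]$, let $\mu$ be the torus measure given the holes, and put $\Phi(\beta,\rho)=\mathbb E\,\mu(F)$. Then
$$\partial_\beta\Phi=\sum_x\mathbb E\operatorname{Cov}_\mu(F,f_x),\qquad-\partial_\rho\Phi=\sum_x\mathbb E\,h_x.$$
Here $f_x$ is the translate of $f$. The term $h_x$ is the average of $\mu(F)-\mu(F\mid B\text{ closed})$ over an extra hole $B$ centred uniformly in $x+[0,1)^2$. All terms are nonnegative.

Put $S=N^2\Delta(N)$. By (1), $\beta_c-\beta_0\le C(C_0)/S$. We consider only $\rho\le C(C_0)\Delta(r)/S$, so that $\rho r^2=O(\delta^c)$.

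Fix a small $\varepsilon>0$. Below, $o(\cdot)$ refers to $N\to\infty$ followed by $\delta\to0$. We shall find a piecewise constant function $\alpha(\beta)\in[c,C]$, independent of $F$, such that
$$\big|\partial_\beta\Phi+\alpha\Delta(r)\,\partial_\rho\Phi\big|\le C\varepsilon\,\partial_\beta\Phi+o(S).\tag{7}$$

The scales $k,m,R$ below are powers of two, at most a small multiple of $N$. The ratio $R/r$ is large, and bounded in terms of $\varepsilon$. Call $x$ *$m$-free* if no hole meets $\Lambda_{9m}(x)$.

Let $O_{x,m}$ be the difference between the means of $F$ when $\Lambda_m(x)$ is declared all open, overriding any holes, and all closed. It increases with $m$, and it does not depend on holes inside $\Lambda_{m-1}(x)$.

**Step 1: the boundaries of the quads.** Let $F^{x,m}(\omega)$ be the maximum of $F$ over all changes inside $\Lambda_m(x)$ whose partition of $\partial\Lambda_m(x)$ is at most that of $\omega$. This is an increasing function of that partition and of the outside edges. It also increases with $m$.

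A crossing depends on the inside of a box only through its partition, unless the box meets the boundary of the quad. Hence $0\le F^{x,m}-F\le b_{x,m}$, where, summing over the factors of $F$,
$$b_{x,m}=\sum\frac1w\int_{-w}^0 1\{\Lambda_m(x)\text{ meets }\partial Q_s,\ \Lambda_{2m}(x)\text{ is pivotal for }A_s\}\,ds.$$
This function depends only on edges outside $\Lambda_{2m}(x)$. For $m$-free $x$, (2) shows that conditioning on $\Lambda_m(x)$ changes its mean by a bounded factor.

For $m$-free $x$, we claim that the event in the integral has probability at most $C\mu(A_{s-s'}\setminus A_{s+s'})$, where $s'=C_Fm/N$.

Suppose that the box meets the top or bottom side of $Q_s$. Condition on the edges outside $\Lambda_{8m}(x)$, and use FKG with an open circuit around $\Lambda_{2m}(x)$. This bounds the probability by $C$ times the probability that $A_s$ holds but fails when $\Lambda_{8m}(x)$ is closed. That event lies in $A_s\setminus A_{s+s'}$, because $Q_{s+s'}$ avoids $\Lambda_{8m}(x)$. For the left and right sides, the dual argument gives $A_{s-s'}\setminus A_s$. This proves the claim.

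For each $s$, at most $C_FNm$ points $x$ contribute. Integrating in $s$ gives
$$\sum_{x\ m\text{-free}}\mu(b_{x,m})\le C_Fm^2.$$
Put $e_{x,m}=\sum_{k\le m}1\{x\text{ is }k\text{-free}\}\,\Delta(k)\mu(b_{x,k})$. Telescope $F^{x,m}-F$ over scales, and use $\|\gamma\|_k\le C\Delta(k)$ on each difference $F^{x,2k}-F^{x,k}$. With (1), this yields
$$|\operatorname{Cov}_\mu(F^{x,m}-F,f_x)|\le Ce_{x,m}\quad\text{for $m$-free }x,\qquad\sum_xe_{x,m}\le C_Fm^2\Delta(m).\tag{8}$$
Taking $m$ of order $N$ shows in particular that
$$\partial_\beta\Phi(\beta,0)\le C_{F,M,C_0}\,S.\tag{9}$$

**Step 2: influences are controlled by $\partial_\beta\Phi$.** Put $I(m)=\Delta(m)\sum_x\mathbb E\,O_{x,m}$. We claim that
$$I(m)\le C\,\partial_\beta\Phi+o(S)\qquad\text{for }R\le m\le32R,\tag{10}$$
with $C$ independent of $\varepsilon$.

Let $m\ge R$, and let $x$ be $64m$-free. Apply Proposition 9, with a small parameter $\varepsilon_0$, to the edge charge at $x$. Test it against the conditional mean of $F^{x,64m}$ given $\Lambda_{64m}(x)$. Step 1 gives
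$$\Delta(m)O_{x,m}\le\varepsilon_0\Delta(m)O_{x,64m}+C_{\varepsilon_0}\big(\operatorname{Cov}_\mu(F,f_x)+e_{x,64m}\big).$$
The event that $x$ is not $64m$-free has probability at most $C\rho m^2$, and it is independent of $O_{x,1024m}$. Summing over $x$,
$$I(m)\le C(\varepsilon_0+\rho m^2)\,I(1024m)+C_{\varepsilon_0}\partial_\beta\Phi+C_{\varepsilon_0,F}\,m^2\Delta(m).$$

We may iterate this $c\log(1/\delta)$ times while keeping $\rho m^2\le\varepsilon_0$ and $m=o(N)$. At the last scale, use the trivial bound $I\le CM^2\delta^{-2}S$. If $\varepsilon_0$ is small enough, depending only on $q$, this last term has coefficient at most $\delta^3$. This proves (10).

**Step 3: $R$-free points.** Take $\mu_0=\phi^1_{2R}$ as reference measure, with edge charge $\gamma$. For a hole $B$ centred in $[0,1)^2$, put $\nu_B=\mu_0-\mu_0(\cdot\mid B\text{ closed})$. This is a charge on $\Pi_{3r}$, and $\nu_B\succeq0$. Let $\nu$ be $\Delta(r)$ times its average over $B$.

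Since $\gamma\preceq C\Delta(r)\chi_{r/8}$, Lemmas 4(b) and 7 give
$$\nu_B(T_R)\ge c\,\chi_{r/8}(T_R)\ge c\,\Delta(R)/\Delta(r).$$
Thus $[\nu]_R\ge c$. For $R/r$ large, Theorem 5 provides $\alpha\in[c,C]$ with $[\gamma-\alpha\nu]_R<\varepsilon$. By continuity in $\beta$, we may take $\alpha$ piecewise constant. We may also assume that $\Delta(R)\le\varepsilon\Delta(r)$.

Let $x$ be $R$-free, and translate it to the origin. Let $G(\pi_R)$ be the conditional mean of $F^{x,R}$ given $\Lambda_R$. Let $g(\pi_R)\le C$ be the density of $\mu$ with respect to $\mu_0$ on $\Lambda_R$. The function $H=g\,(G-\mu G)$ satisfies $|H|\le CO_{x,R}$, and
$$\operatorname{Cov}_\mu(G,f)=\gamma(H),\qquad\mu(G)-\mu(G\mid B\text{ closed})=\frac{\nu_B(H)}{1-\nu_B(g)}.$$
By Lemma 7, $\|\nu_B\|_R\le C\Delta(R)/\Delta(r)\le C\varepsilon$. With Step 1, it follows that
$$|\operatorname{Cov}_\mu(F,f_x)-\alpha\Delta(r)h_x|\le C\varepsilon\Delta(R)O_{x,R}+C_\varepsilon e_{x,R}.$$
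By (8) and (10), the $R$-free points contribute at most $C\varepsilon\,\partial_\beta\Phi+o(S)$ to the left side of (7).

**Step 4: the other points.** We have $h_x\le O_{x,16R}$. By the independence used in Step 2, the terms $\Delta(r)h_x$ at non-free points contribute at most $C_\varepsilon\rho R^2I(16R)$.

For the covariances, we may assume that $x$ lies in no hole, as otherwise $f_x=0$. Let $k\le R$ be the smallest scale at which $x$ is not $k$-free. Then
$$\operatorname{Cov}_\mu(F,f_x)\le C\Delta(k)\big[\mu(F)-\mu(F\mid\Lambda_{2k}(x)\text{ closed})\big]+Ce_{x,R}.$$
This is immediate for $k=1$. For $k>1$ it follows from (8) and Lemmas 7 and 4(b) at scale $k/2$.

Some hole lies within distance $13k$ of $x$. The bracket is at most the drop in the mean of $F$ when the radius of that hole grows by $20k$. For each $k$, a given hole is used in this way by at most $C(r+k)k$ points.

The mean of $F$ is monotone in the radius of a hole. So for a hole centred at $y$, averaging over its radius bounds the drop by $C\min(1,k/r)\,O_{\lfloor y\rfloor,32R}$. By the Mecke formula, the brackets contribute at most
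$$C\rho\sum_{k\le R}k^2\Delta(k)\sum_y\mathbb E\,O_{y,32R}\le C\rho R^2I(32R).$$
Since $\rho R^2=o(1)$, (8) and (10) complete the proof of (7).

**Step 5: integration.** Write $\varepsilon'$ for the coefficient $C\varepsilon$ in (7), and put $A(\beta)=\Delta(r)\int_\beta^{\beta_c}\alpha$. Starting from $(\beta,0)$, integrate (7) along the two curves $d\rho=(1\pm\varepsilon')^{-1}\alpha\Delta(r)\,d\beta$. This gives
$$\Phi\Big(\beta_c,\frac{A(\beta)}{1-\varepsilon'}\Big)-o(1)\le\Phi(\beta,0)\le\Phi\Big(\beta_c,\frac{A(\beta)}{1+\varepsilon'}\Big)+o(1).$$
Set $\rho=A(\beta_0)/(1+\varepsilon')$. Then $\rho=A(\beta_1)/(1-\varepsilon')$ for some $\beta_1$ with $0\le\beta_1-\beta_0\le C\varepsilon(\beta_c-\beta_0)$.

Up to $o(1)$, the value $\Phi(\beta_c,\rho)$ therefore lies between $\Phi(\beta_0,0)$ and $\Phi(\beta_1,0)$. By (9), these differ by at most $C_{F,M,C_0}\,\varepsilon$. Taking $\varepsilon$ small finishes the proof. ∎

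## 5. Rotational invariance

**Lemma 11.** Fix $M$ and $\delta$. Take two sequences of square lattices, possibly rotated, with meshes tending to zero. Suppose that their critical models converge to the same law $P_c$. Let $\Psi_k,\Psi'_k$ be the corresponding models with holes, with intensities $\kappa_k\to\kappa$ and $\kappa'_k\to\kappa'\le\kappa$. Then, for every test function $F$,
$$\limsup_k\Psi_k(F)\le\liminf_k\Psi_k'(F).$$

*Proof.* Use macroscopic units. Let $U$ be a finite union of disks, and let $U^\eta$ be its $\eta$-neighbourhood, with $\eta$ small.

Choose finitely many tiny rectangles in $U^{\eta/2}$ such that every path of diameter $\eta$ starting in $U$ crosses one of them widthwise. Let $G=\prod_i(1-F_i)$, where $F_i$ is a test function that equals $1$ when the $i$th rectangle is so crossed, and depends only on a small neighbourhood of it. Then $G$ is continuous and decreasing, and $P_c(G)>0$ by RSW.

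On $\{G>0\}$, the clusters meeting $U$ are too small to affect $F$. Lemma 4(a) and monotonicity give, on either lattice,
$$\phi_{p_c}(F\mid U^\eta\text{ closed})\le\frac{\phi_{p_c}(FG)}{\phi_{p_c}(G)}\le\phi_{p_c}(F\mid U\text{ closed}).$$
The middle term tends to $P_c(FG)/P_c(G)$ along both sequences. Average over the holes and use Fatou's lemma. As $\eta\to0$, enlarging all radii by $\eta$ changes the law of the holes by $o(1)$ in total variation. This proves the claim for a common fixed intensity. The general case follows from continuity and monotonicity in the intensity. ∎

*Proof of Theorem 1(a).* Up to the mesh size, a quad is crossed exactly when it has no transversal dual crossing. So by duality it suffices, here and in Theorem 2, to treat $p\uparrow p_c$.

Let $P$ be a limit along $p_k$, with $N_k=\xi(p_k)$. Pass to a subsequence along which the critical models of mesh $1/N_k$ converge. By [DKKMO], their rotations by any fixed angle have the same limit.

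Let $F'$ be the corresponding rotation of a test function $F$. Apply Theorem 10 to both, and pass to a subsequence along which $\kappa_k$ converges. The holes are isotropic, so $\Psi_k(F')$ is the mean of $F$ in the model with holes on the rotated lattice. Lemma 11, used in both directions, gives $\Psi_k(F)-\Psi_k(F')\to0$. Thus $|P(F)-P(F')|\le2\eta$ for every $\eta>0$. ∎

## 6. The Wulff crystal and uniqueness of the limit

Let $p<p_c$, and let $B(z,s)$ denote a Euclidean ball. Gluing translates of a connection with RSW circuits and FKG gives
$$\phi_p\big(B(y,\xi)\leftrightarrow B(z,\xi)\big)\le Ce^{-\tau_p(z-y)}.\tag{11}$$

For a converse we use skeletons, as in [CIV], but at scale $\xi$. For $K$ large, put $K^+=K+\sqrt K$ and
$$a_K=\phi_p\big(B(0,\xi)\leftrightarrow B(0,K\xi)^c\big).$$
Points $z_1,\dots,z_k$ of the grid $\lfloor\xi\rfloor\mathbb Z^2$ form a *skeleton* if each $B(z_i,\xi)$ is joined to $B(z_i,K\xi)^c$ by an open path avoiding all $B(z_j,K^+\xi)$ with $j<i$. These $k$ events depend on sets about $\sqrt K\xi$ apart. By (3),
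$$\phi_p(z_1,\dots,z_k\text{ is a skeleton})\le(2a_K)^k.\tag{12}$$

*Proof of Theorem 1(b).* Let $\tau_-$ and $\tau_+$ be the minimum and maximum of $\xi\tau_p$ on the unit circle. Then $c\le\tau_-\le1\le\tau_+\le C$.

Given an open path from $0$ to $x$, set $z_1=0$. Let $z_{i+1}$ be the grid point nearest to the vertex following the last visit to $B(z_i,K^+\xi)$. This gives a skeleton with at least $|x|/((K^++2)\xi)-2$ points, and each point has at most $CK^2$ choices. Letting $x\to\infty$ in a minimising direction, (12) yields
$$CK^2a_K\ge e^{-(K^++2)\tau_-}.$$

In units of $\xi$, for a unit vector $u$, consider crossings in direction $u$ of
$$R_K(u)=\{|x\cdot u|\le\tfrac K2,\ |x\cdot u^\perp|\le2K\},\qquad R'_K(u)=\{|x\cdot u|\le\tfrac{K-1}2,\ |x\cdot u^\perp|\le3K\}.$$
The event defining $a_{K+4}$ forces a crossing of one of $CK$ fixed lattice translates of rectangles $R_K(u)$. So for some direction $u$,
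$$\phi_p(R_K(u)\text{ is crossed})\ge e^{-K\tau_--C\sqrt K}.$$

If $v$ is a maximising direction for $\tau_p$, convexity gives $\xi\tau_p(x)\ge\tau_+\,x\cdot v$ for all $x$. So by (11),
$$\phi_p(R'_K(v)\text{ is crossed})\le CK^2e^{-K\tau_+}.$$

Choose a test function $F_K$ lying between the crossing indicators of $R_K(u)$ and $R'_K(u)$ for all $u$ near $(1,0)$. Take any sequence $p\uparrow p_c$ along which $\tau_\pm$ converge and the rescaled measures converge to some $P$. By Theorem 1(a), all rotations of $F_K$ have the same $P$-mean. By compactness of the circle,
$$e^{-K\lim\tau_--C\sqrt K}\le P(F_K)\le CK^2e^{-K\lim\tau_+}.$$
Letting $K\to\infty$ gives $\lim\tau_-=\lim\tau_+=1$. ∎

The same bounds give the following, as $p\uparrow p_c$ and then $K\to\infty$, uniformly in the orientation and in $K'\in[4K,8K]$:
$$\phi_p(\text{a }K\xi\times K'\xi\text{ rectangle is crossed widthwise})=e^{-K+o(K)}.\tag{13}$$
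For the lower bound, note that the argument is unchanged if the half-widths $2K$ and $3K$ are replaced by $1.2K$ and $1.5K$.

*Proof of Theorem 2.* Let $P$ and $P'$ be subsequential limits of subcritical models with meshes $1/N\asymp1/\xi(p)$. We claim that they are ordered: either $P(F)\le P'(F)$ for all test functions, or the reverse holds for all.

Otherwise, choose $F_1,F_2$ giving strict inequalities in opposite directions. Apply Theorem 10 to both sequences, with the same $M$ and $\delta$ and with $\eta$ small. Along subsequences the two intensities converge. By hypothesis the critical limits agree, so Lemma 11 orders the two models with holes in the same way for $F_1$ and $F_2$. This is a contradiction.

Now let $P$ and $P'$ be limits with $N=\xi(p)$. Let $P^a$ be the dilation of $P$ by $a$, which is a limit with $N=\xi(p)/a$. By (13), $P^a(F_K)=e^{-K/a+o(K)}$, while $P'(F_K)=e^{-K+o(K)}$. The order is therefore forced:
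$$P^a(F)\le P'(F)\le P^b(F)\qquad\text{for }a<1<b.$$
Letting $a,b\to1$ gives $P=P'$. ∎

## 7. Phase coexistence: proof of Theorem 3

Couple the spins with the wired FK measure, and declare all edges outside $\Lambda_n$ open, with colour $v_1$. The dual configuration is dominated by $\phi_{p^*}$.

We need two one-arm estimates:
$$\phi^1_{2d}(0\leftrightarrow\partial\Lambda_d)\le C\theta\,(1+\xi/d)^{1/2},\qquad\phi_p(0\leftrightarrow\partial\Lambda_d)\sim\theta\quad\text{as }d/\xi\to\infty.\tag{14}$$

For the first, [DM] gives $\theta\asymp\phi_{p_c}(0\leftrightarrow\partial\Lambda_L)$, together with stability and quasi-multiplicativity of one-arm probabilities below $L$. Combine these with the classical bound $\phi_{p_c}(\Lambda_d\leftrightarrow\partial\Lambda_L)^2\ge cd/L$. That bound follows from FKG and self-duality, since an interface crossing a box of side $L$ meets one of $O(L/d)$ boxes of side $d$ on its midline. The second estimate follows from FKG and Decay.

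Tile the plane by *cells* of side $\xi$, grouped into *blocks* of side $b\sim\xi t^{1/4}$. A dual cluster is *large* if its diameter is at least $b/10$. A block is *clean* if no large dual cluster comes within $2b$ of it.

All open paths of diameter at least $b$ that meet a clean block belong to one cluster. Its colour is the colour of the block. Adjacent clean blocks share this cluster. Let $u_n(y)$ be the colour of the block containing $ny$, or $v_1$ if that block is not clean.

### Step 1: $X_n$ is superexponentially close to $u_n$

We adapt the coarse graining of [P]. The additional difficulty is that $1/\theta$ is unbounded.

Let $Z$ be a coordinate of the total spin in the intersection of a cell with $\Lambda_n$. We first show that, under any spin boundary condition on that set,
$$\mathbb E\exp\big(c|Z|/(\theta\xi^2)\big)\le C.\tag{15}$$

The associated FK measure is dominated by the wired one. Given the edges, a product of spin coordinates at $x_1,\dots,x_k$ has mean zero unless each point is connected to another or to the boundary. Let $d_i$ be the distance from $x_i$ to the other points and the boundary. Applying (14) in disjoint boxes bounds the modulus of the mean by $\prod_iC\theta\,(\xi/(1+d_i))^{1/2}$.

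Following [JSW], sum over the at most $k^k$ maps that send each point to its nearest neighbour or to the boundary. For each map, sum out the leaves first. Then sum over the cycles, using $\sum_{x,y}\xi/(1+|x-y|)\le C\xi^4$ as a Hilbert–Schmidt bound. This gives $\mathbb EZ^k\le(Ck\theta\xi^2)^k$ for even $k$, and hence (15).

Call a block *good* if:

- it is clean;
- the number of its sites connected to distance $b$ is within $\varepsilon\theta b^2$ of $\theta b^2$;
- the spins at its other sites have a sum of norm at most $\varepsilon\theta b^2$.

Under $\phi_p$, a block is good with probability tending to $1$. Indeed, if $|x-y|\ge\sqrt{b\xi}$, then (3) and (14) show that both points are connected to distance $\sqrt{b\xi}/4$ with probability $(1+o(1))\theta^2$. By FKG, both are connected to infinity with probability at least $\theta^2$. So they lie in a common finite cluster with probability $o(\theta^2)$. By (14), closer pairs contribute $o(\theta^2b^4)$ to the two relevant second moments. Chebyshev's inequality and Decay give the assertion.

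By (3), the same holds given the edges beyond distance $4b$, for blocks that far from $\partial\Lambda_n$. There are $\asymp t^{3/2}$ blocks. Splitting them into boundedly many well-separated families shows that, outside an event of probability $e^{-c_\varepsilon t^{3/2}}$, at most a fraction $\varepsilon$ are bad.

Any fixed family comprising a fraction $\varepsilon$ of the blocks contains $O(\varepsilon t^2)$ cells. By (15) and the Markov property, the norms of their total spins sum to at most $C\varepsilon\theta n^2$, outside an event of probability $e^{-\varepsilon t^2}$. There are at most $2^{Ct^{3/2}}$ such families. Therefore, for every $\eta>0$,
$$\mathbb P\big(\operatorname{dist}(X_n,u_n)>\eta\big)\le e^{-c_\eta t^{3/2}}.$$
It remains to prove the large deviation principle for $u_n$ in $L^1(D)$. The level sets of $\mathcal J$ are compact in that space.

### Step 2: upper bound

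Fix $\ell>0$ and take $K=t^{1/8}$. For the dual model, (11) and Theorem 1(b) give $a_K\le e^{-K(1-o(1))}$. Let $\mathcal G$ be the event that there is no dual skeleton with $k=\lceil\ell t/K\rceil$ points. By (12),
$$\mathbb P(\mathcal G^c)\le(Ct^2a_K)^k\le e^{-\ell t(1-o(1))}.$$
It suffices to show that on $\mathcal G$, the $L^1$ distance from $u_n$ to $\{\mathcal J\le\ell\}$ tends to zero uniformly.

*A forest.* Let $\Gamma$ be a union of $j$ large dual clusters. Build a skeleton greedily. Let $V$ be the union of the balls $B(z_i,K^+\xi)$ chosen so far, and pick $y\in\Gamma$ farther than $(K+3)\xi$ from $V$.

- If the cluster of $y$ misses $V$, start a new tree at the grid point nearest to $y$.
- Otherwise, follow the cluster from $y$ until just before it enters $V$. Add the nearest grid point, and join it to an earlier point by a segment of length at most $(K^++2)\xi$.

Stop when no such $y$ remains. On $\mathcal G$, we obtain a forest of at most $j$ trees and total length at most $(\ell+o(1))n$. Its vertex set is within Hausdorff distance $3K\xi$ of $\Gamma$.

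*Clusters of diameter below $\varepsilon n$.* Apply the construction to all large clusters. A large cluster of diameter $d$ has at least $cd/(K\xi)$ skeleton points within $2d$ of each of its points. Around each one with $d<\varepsilon n$, draw a disk of radius $100d$. By the Vitali covering lemma, the union $\mathcal Z$ of these disks has area at most $C\varepsilon\ell n^2$.

*The remaining clusters.* Let $\Gamma_\varepsilon$ be the union of the dual clusters of diameter at least $\varepsilon n$. Select at most $\sqrt t$ of them whose union is $o(n)$-dense in $\Gamma_\varepsilon$, and build their forest. Successively join trees that lie within $7K\xi$ of each other, at a total cost $o(n)$.

Every component now has diameter at least $\varepsilon n/2$, so their number is bounded. By Gołąb's theorem on the lower semicontinuity of length, along a subsequence $n^{-1}\Gamma_\varepsilon$ converges to a compact set $T$ of length at most $\ell$.

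Clean blocks of different colours are separated by a large dual circuit. So on each compact connected subset of $T^c$, the function $u_n$ is eventually constant outside $n^{-1}\mathcal Z$. A diagonal argument gives a function $u$ that is locally constant off $T$, equals $v_1$ outside $D$, and satisfies $\limsup\|u_n-u\|_1\le C\varepsilon\ell$. Its interfaces lie in $T$, so $\mathcal J(u)\le\ell$. Since $\varepsilon$ is arbitrary, the upper bound follows.

### Step 3: lower bound

By the density of polygonal partitions [BCG] and a slight shrinking, it suffices to treat profiles $u$ whose interface $T$ is a finite union of segments in the interior of $D$.

Fix $\varepsilon$, then $K$ large, and let $v$ be the direction of a segment. By (13), there are two balls of radius $\xi$, at opposite sides of $\xi R_K(v)$, that are dual-connected inside it with probability at least $e^{-(1+\varepsilon)K}$. By (11) and Theorem 1(b), their centres are at most $(1+2\varepsilon)K\xi$ apart. Their displacement is therefore within $C\sqrt\varepsilon K\xi$ of $K\xi v$.

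Chain translates of this event by FKG, bridging each gap by RSW at cost $e^{-C\sqrt\varepsilon K}$. Join the chains by dual circuits at the vertices of $T$. This produces a dual network following $nT$ within distance $O(K\xi)$. Its probability is at least
$$\exp\big(-(1+C\sqrt\varepsilon)\,t\,\mathcal J(u)\big),$$
and by (3) the same holds in $\Lambda_n$.

Given this event, Decay shows that all blocks farther than $\eta n$ from $nT$ are clean, with probability tending to $1$. For small $\eta$, each face of $T$ then carries one cluster, and different faces carry different clusters. The unbounded face carries the boundary cluster. These clusters receive the colours prescribed by $u$ with probability bounded below. In that case $\|u_n-u\|_1\le C_u\eta$, which proves the lower bound.

### Step 4: the droplet and sharpness

For $q=2$, the isoperimetric inequality shows that the minimisers of $\mathcal J$ on $\{X(D)\le4-2a\}$ are the disks of area $a$. The minimum $2\sqrt{\pi a}$ is continuous in $a$. Concentration follows from the large deviation principle.

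For sharpness, take an open subset $\mathcal U$ of the conditioning event that contains a finite-perimeter profile and is at positive distance from those disks. The lower bound holds along every sequence with $p\downarrow p_c$ and $t\to\infty$. So there is $t_0$ such that $\mathbb P(X_n\in\mathcal U)\ge e^{-Ct}$ whenever $t\ge t_0$ and $p$ is near $p_c$. Hence concentration fails when $t$ is held at any constant above $t_0$.

For the Ising model $\xi\asymp(T_c-T)^{-1}$, and so $\nu_{\mathcal W}=1$. ∎
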